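\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Oh{\mathcal{O}}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\spec{spec}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\numberwithin{lem}{section}

\title[Spectral uniqueness in $1D$]{A spectral uniqueness theorem for $1D$ semiclassical Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth confining potential on $\R$ with no critical points near infinity is determined, up to translation and reflection, by its semiclassical spectrum modulo exponentially small errors. No genericity, symmetry or analyticity is assumed. Errors $\Oh(\exp(-h^{-\gamma}))$ for all $\gamma<1$ are too large for this conclusion. The proof is based on the local Borg--Marchenko theorem and the convexity of the indicator of an entire function.
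\end{abstract}

\maketitle

\section{Introduction}

We study the inverse spectral problem for the operator
\[
P_V=-h^2\frac{d^2}{dx^2}+V(x),\qquad h>0,
\]
on $L^2(\R)$. By a \emph{potential} we mean an $h$-independent function
\[
V\in C^\infty(\R;\R),\qquad V(x)\to\infty\ \text{ as }|x|\to\infty .
\]
The eigenvalues $\lambda_1^V<\lambda_2^V<\cdots$ of $P_V$ are functions of $h$. They do not change when $V(x)$ is replaced by $V(x_0\pm x)$, and we call two potentials \emph{isometric} if they are related in this way. We measure the distance between the spectra of $P_V$ and $P_W$ below an energy $E$ by
\[
\delta_E(h)=\max\big\{|\lambda_j^V-\lambda_j^W|:\ \min(\lambda_j^V,\lambda_j^W)\le E\big\},
\]
with $\max\emptyset=0$. Guillemin and Hezari \cite{GH} proved that a certain pair with $\delta_E(h)=\Oh(h^\infty)$ is not isospectral. Our main result replaces this example by a uniqueness theorem.

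\begin{thm}\label{main}
Let $V$ and $W$ be potentials, and suppose that $V'(x)\neq0$ for all sufficiently large $|x|$. If for every $E$ there is $c>0$ such that
\begin{equation}\label{close}
\delta_E(h)=\Oh(e^{-c/h})\qquad\text{as }h\to0,
\end{equation}
then $V$ and $W$ are isometric.
\end{thm}

Nothing further is assumed about $W$, and $V$ is arbitrary on a compact set. It may have many wells, identical wells, or flat pieces. Since each $\lambda_j$ is analytic in $h>0$ \cite[Ch.~VII]{K}, it follows that for \emph{every} potential $W$ not isometric to such a $V$ there is an index $j$ with $\lambda_j^V\ne\lambda_j^W$ for all $h$ outside a discrete subset of $(0,\infty)$.

If the two potentials have the same symmetric tails, one value of $h$ suffices.

\begin{thm}\label{oneh}
Let $V$ and $W$ be potentials with $V(x)=W(x)=V(-x)$ for all sufficiently large $|x|$. If for some $h>0$ we have $\lambda_j^V=\lambda_j^W$ for all but finitely many $j$, then $W(x)\equiv V(x)$ or $W(x)\equiv V(-x)$.
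\end{thm}

In particular, for the pair of \cite{GH} infinitely many eigenvalues differ at every $h>0$. Our last result shows that the power of $h$ in \eqref{close} is sharp.

\begin{thm}\label{sharp}
There are non-isometric potentials $V^\pm(x)=x^2+\alpha(x)+\beta(\pm x)$, with $\alpha,\beta\in C_0^\infty(\R)$ and with $0$ as their only critical point, such that $\delta_E(h)=\Oh(\exp(-h^{-\gamma}))$ for every $E$ and every $\gamma<1$.
\end{thm}

Pairs of this form are due to Colin de Verdi\`ere \cite{C}, who showed that their spectra agree up to $\Oh(h^\infty)$ and asked for a proof that they are not equal. They are the counterpart of the Penrose--Lifshits domains, which Fulling and Kuchment \cite{FK} proved to be non-isospectral. In \cite{GH} the bumps $\alpha,\beta$ are chosen so that the ground state eigenvalues differ for all $h$ outside a sequence. West \cite{W} then proved the exponential lower bound for $|\lambda_j^+-\lambda_j^-|$ conjectured in \cite{GH}. His argument treats a pair of this form, each fixed $j$, and $h$ small depending on $j$.

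Earlier uniqueness results use asymptotic expansions in powers of $h$, so they must exclude these pairs by some hypothesis. Analyticity is assumed in \cite{GU,H,CG} and radial symmetry in \cite{DHV}. Recent results in dimension two \cite{Wa,Wei} recover the Taylor series at a minimum. The work closest to Theorem \ref{main} is \cite{C}; see also \cite{Gu,GW}. There a single well is recovered from the spectrum modulo $o(h^2)$, under a finite order condition at the minimum and a generic symmetry defect. For several wells it is assumed in addition that all critical points have finite order and distinct critical values, and that the periods of different wells are weakly transverse. Theorem \ref{main} needs none of these conditions. It uses finer data, and Theorem \ref{sharp} shows that it has to.

\subsection{Remarks}
\begin{itemize}
\item We expect Theorem \ref{main} to hold for all potentials, but we have not been able to treat a $V$ with an unbounded set of critical points. Also, the theorem gives no lower bound for a fixed index $j$ as $h\to0$, so it does not contain the estimate of \cite{W}.

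\item Uniqueness fails without confinement. Let $\varphi\in C_0^\infty(\R)$ have connected support and no axis of symmetry. Take widely separated $x_1<x_2<x_3$ with unequal gaps, and put $V=\sum\varphi(x-x_i)$ and $W=\sum\varphi(x_i-x)$. In the basis of plane waves, reflecting $\varphi$ changes its transfer matrix from $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ to $\left(\begin{smallmatrix}a&-c\\-b&d\end{smallmatrix}\right)$. For $bc\ne0$ this is conjugation by a diagonal matrix, which commutes with translations. So $V$ and $W$ have the same transmission coefficient, eigenvalues and resonances for all $h$, although they are not isometric.

\item Theorem \ref{oneh} fails if the tails are only required to agree asymptotically, since the harmonic oscillator has rapidly decaying isospectral perturbations \cite{MT}. Its proof is a count of zeros in the manner of Hochstadt and Lieberman \cite{HL}; compare \cite{ET}.
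\end{itemize}

\section{Proof of Theorem \ref{main}}

For an energy $E$ and an interval $I$ put
\[
A(I)=\int_I(E-V)_+^{1/2}\,dx,\qquad S(I)=\int_I(V-E)_+^{1/2}\,dx .
\]
We will use \emph{Abel's uniqueness theorem}: if a distribution $\nu$ vanishes near $-\infty$, and $\nu*y_+^{1/2}$ or $\nu*y_+^{-1/2}$ vanishes on $(-\infty,y_1)$, then so does $\nu$. (Convolve with $y_+^{-1/2}$ and differentiate.)

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{invariants} below there is $E_0$ such that for $y\ge E_0$ the equations $V=y$ and $W=y$ have exactly two solutions each, $f_-(y)<f_+(y)$ and $g_-(y)<g_+(y)$. These are smooth in $y$, and with $F=f_++f_-$ and $\tilde F=g_++g_-$,
\begin{equation}\label{flip}
f_+-f_-=g_+-g_-,\qquad |F'|=|\tilde F'| .
\end{equation}
Replacing $W$ by an isometric potential changes $\tilde F$ to $\pm\tilde F+\text{const}$.

\emph{Step 1: after an isometry, $V=W$ outside a compact set.} If $F'=0$ for all large $y$, this follows from \eqref{flip}. Otherwise take $y_1>E_0$ with $F'(y_1)\neq0$. By \eqref{flip} we can arrange that $\tilde F=F$ near $y_1$. Let $y_0\ge E_0$ be the smallest number such that $\tilde F=F$ on $[y_0,y_1]$, and suppose that $y_0>E_0$. Put $a=f_-(y_0)$ and $b=f_+(y_0)$. Since $g_\pm-f_\pm=(\tilde F-F)/2$, we have $V=W$ on $[f_-(y_1),a]\cup[b,f_+(y_1)]$, and $a,b\in\supp(V-W)$. Lemma \ref{high} below then gives
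\[
0=A[b,f_+(E)]-A[f_-(E),a]=\int_{y_0}^E(E-y)^{1/2}F'(y)\,dy,\qquad y_0<E<y_1 .
\]
So $F'=0$ on $(y_0,y_1)$, contradicting $F'(y_1)\ne0$. Hence $\tilde F=F$ on $[E_0,y_1]$. Now $y_1$ can be taken arbitrarily large, and only two isometries achieve $\tilde F(E_0)=F(E_0)$. One of them therefore gives $\tilde F=F$ on $[E_0,\infty)$.

\emph{Step 2: conclusion.} Suppose that $V-W\not\equiv0$, and let $[a,b]$ be the convex hull of its support. By Lemma \ref{all} below, $P_V$ and $P_W$ are isospectral and $A(-\infty,a]=A[b,\infty)$ for every $E$. By Abel's theorem, the restrictions of $V$ to $(-\infty,a]$ and to $[b,\infty)$ have the same distribution function. For large $y$ this says that $a-f_-(y)=f_+(y)-b$. So $V$ is even about $(a+b)/2$ outside a compact set, and Theorem \ref{oneh}, proved independently in \S\ref{sec:oneh}, finishes the proof.
\end{proof}

We now state the lemmas used above. We begin with a standard consequence of Agmon's estimate.

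\begin{lem}\label{agmon}
Let $V_1,V_2$ be smooth real functions on closed intervals $I_1,I_2$, tending to $\infty$ at infinite ends, and impose Dirichlet conditions at finite ends. Suppose that for some $\eta>0$ the sets $\{V_i<E+\eta\}$ coincide and $V_1=V_2$ there. Then $\delta_E(h)=\Oh(e^{-c/h})$ for this pair, for some $c>0$.
\end{lem}

\begin{proof}
Let $\chi$ be a smooth real cutoff supported in that set and equal to $1$ on $\{V_1\le E+\eta/2\}$. The operator $P_{V_1}$ has $\Oh(1/h)$ eigenvalues $\lambda_j\le E+\eta/4$. The corresponding normalized real eigenfunctions $u_j$ are $\Oh(e^{-c/h})$ in $L^2(\{\chi\ne1\})$ \cite[Ch.~6]{DS}. Since
\[
\langle P_{V_2}\chi u_i,\chi u_j\rangle=\tfrac12(\lambda_i+\lambda_j)\langle\chi u_i,\chi u_j\rangle+h^2\langle\chi'u_i,\chi'u_j\rangle,
\]
the min-max principle gives $\lambda_j^{V_2}\le\lambda_j^{V_1}+\Oh(e^{-c'/h})$ for these $j$. Now exchange $V_1$ and $V_2$.
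\end{proof}

In the rest of this section and in \S\ref{sec:complex}, $V$ and $W$ satisfy the hypotheses of Theorem \ref{main}. The next lemma is essentially from \cite{C}, and it is all that we take from the trace invariants.

\begin{lem}\label{invariants}
The push-forward measures $V_*dx$ and $W_*dx$ are equal. If $E_0$ exceeds all critical values of $V$, then every $y\ge E_0$ is a regular value of $V$ and of $W$, taken exactly twice by each, and \eqref{flip} holds.
\end{lem}

\begin{proof}
For $\phi\in C_0^\infty(\R)$ one has \cite{C,GW}
\[
2\pi h\Tr\phi(P_V)=\iint\phi(\xi^2+V)\,dx\,d\xi+\frac{h^2}{12}\iint (V')^2\phi'''(\xi^2+V)\,dx\,d\xi+\Oh(h^4).
\]
By Lemma \ref{agmon} no growth condition on $V$ is needed here. By \eqref{close} both coefficients are the same for $W$. Abel's theorem then gives
\begin{equation}\label{push}
V_*dx=W_*dx,\qquad V_*\big((V')^2dx\big)=W_*\big((W')^2dx\big).
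\end{equation}
If $y\ge E_0$, then $\{|V-y|<\epsilon\}$ has measure $\Oh(\epsilon)$. If $y$ were a critical value of $W$, then $\{|W-y|<\epsilon\}$ would have measure at least $c\sqrt\epsilon$. So $y$ is regular for $W$. Neither function takes the value $y$ three times, since it would then have a local maximum above $y$.

On $[E_0,\infty)$ the measures in \eqref{push} have densities $f_+'-f_-'$ and $1/f_+'-1/f_-'$. These determine $f_+'f_-'$, and hence $(F')^2$. Finally, $f_+(y)-f_-(y)$ is the measure of $\{V\le y\}$.
\end{proof}

The two remaining lemmas are the core of the argument. Each says that the two ends of the region where $V\neq W$ cut off equal actions.

\begin{lem}\label{high}
Let $E>E_0$, $x_\pm=f_\pm(E)$ and $p'<x_-<a<b<x_+<q'$. Suppose that $V=W$ on $[p',a]\cup[b,q']$ and that $a,b\in\supp(V-W)$. Then $A[x_-,a]=A[b,x_+]$.
\end{lem}

\begin{lem}\label{all}
Suppose that $V-W\not\equiv0$ has compact support, with convex hull $[a,b]$. Then $\spec(P_V)=\spec(P_W)$ for every $h$, and $A(-\infty,a]=A[b,\infty)$ for every real $E$.
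\end{lem}

\section{Solutions with complex frequency}\label{sec:complex}

We prove Lemmas \ref{high} and \ref{all} by fixing the energy and making $k=1/h$ complex. Let $E$ be a regular value of $V$ and $W$, and consider
\begin{equation}\label{ode}
u''=k^2(V-E)u,\qquad k=re^{i\theta},\quad 0<\theta<\pi/2 .
\end{equation}
Asymptotic statements refer to $r\to\infty$ with $\theta$ fixed. Put
\[
d(I)=S(I)\cos\theta+A(I)\sin\theta,\qquad \|u\|^2=|u|^2+|u'/k|^2,\qquad [u,v]=uv'-u'v .
\]
Let $\omega=(V-E)^{1/2}$ where $V\ge E$, and $\omega=-i(E-V)^{1/2}$ where $V<E$. Then $d(I)=\int_I\re(e^{i\theta}\omega)\,dx$. Both $\re(e^{i\theta}\omega)$ and $\im(e^{i\theta}\bar\omega)$ are positive where $V\ne E$. For a solution $u$, the function $J=\im(k^2u\bar u')$ is nondecreasing, because $J'=\im(k^2)|u'|^2$.

\subsection{Growth of solutions}

\begin{lem}\label{growth}
Let $u=u(x,k)$ be nonzero solutions on a compact interval $[p,q]$ with $J(p)\ge0$. Then $u'/(ku)\to\omega$ locally uniformly on $\{x\in(p,q]:V(x)\ne E\}$, and
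\[
\|u(q)\|=\|u(p)\|\,e^{rd[p,q]+o(r)} .
\]
\end{lem}

\begin{proof}
If the first claim fails, there are $r_\nu\to\infty$ and $x_\nu\to x\in(p,q]$, with $V(x)\ne E$, along which $u'/(ku)$ stays away from $\omega(x)$. A subsequence of $u(x_\nu+t/r_\nu)/\|u(x_\nu)\|$ converges in $C^1_{\rm loc}(-\infty,0]$ to a nonzero function $w=c_+e^{\zeta t}+c_-e^{-\zeta t}$, where $\zeta=e^{i\theta}\omega(x)$. Since $J\ge0$, we have $\im(e^{2i\theta}w\bar w')\ge0$. If $c_-\neq0$, this fails as $t\to-\infty$. So $c_-=0$, which is a contradiction.

With $z=u'/(ku)$ we have
\[
\frac1r(\log\|u\|)'=\frac{\re(e^{i\theta}z)+(V-E)\re(e^{i\theta}\bar z)}{1+|z|^2}.
\]
This is bounded and tends to $\re(e^{i\theta}\omega)$ almost everywhere. Integrating gives the second claim.
\end{proof}

Let $u_p$ be the solution with $u_p(p)=0$, $u_p'(p)=1$. We also allow $p=-\infty$. On a half-line $(-\infty,-\ell]$ where $V\ge E+1$, \eqref{ode} is a Sturm--Liouville equation with positive weight $V-E$, in the limit point case, and $u_{-\infty}$ denotes its Weyl solution \cite[Ch.~9]{T}. It is a limit of multiples of the $u_p$, so it has $J\ge0$. Its logarithmic derivative at $-\ell$ is holomorphic in $\re k>0$.

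If $p_1<p<x$ and $V\ne E$ at $p$ and $x$, then Lemma \ref{growth} gives
\begin{equation}\label{local}
\left|\frac{u_p'}{u_p}-\frac{u_{p_1}'}{u_{p_1}}\right|(x)=\left|\frac{u_{p_1}(p)}{u_p(x)u_{p_1}(x)}\right|=e^{-2rd[p,x]+o(r)} .
\end{equation}
We define $v_q$, $q\le\infty$, in the same way from the right. The mirror images of these statements hold for $v_q$, with $v_q'/(kv_q)\to-\omega$.

\subsection{Moving the boundary}

In this subsection we assume that $-\infty\le p'<a<b<q'\le\infty$, that $V=W$ on the part of $[p',q']$ outside $(a,b)$, and that
\begin{equation}\label{same}
A[a,b]\text{ and }S[a,b]\text{ do not change when $V$ is replaced by $W$.}
\end{equation}
We call points $p\in[p',a)$ and $q\in(b,q']$ \emph{walls}. We assume that $V\neq E$ at $a$, at $b$, and at every finite wall that we use. Let $\tilde u_p$ be the solution of the equation for $W$ that equals $u_p$ to the left of $a$. Taking Wronskians at $b$, define
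\[
R_{p,q}(k)=\frac{[\tilde u_p,v_q]}{[u_p,v_q]},\qquad H_{p,q}(\theta)=\limsup_{r\to\infty}\frac1r\log|R_{p,q}(re^{i\theta})-1| .
\]
The numerator also equals $[u_p,\tilde v_q](a)$, with $\tilde v_q$ defined analogously. So left and right play symmetric roles.

For finite walls $R_{p,q}-1=G_{p,q}/u_p(q)$, where $G_{p,q}(k)=\tilde u_p(q)-u_p(q)$. This is an even entire function of exponential type, real for real $k$. Let $\tau_{p,q}(\theta)=\limsup r^{-1}\log|G_{p,q}(re^{i\theta})|$ be its indicator. By Lemma \ref{growth},
\[
H_{p,q}(\theta)=\tau_{p,q}(\theta)-d[p,q],
\]
and we use this formula to extend $H_{p,q}$ to $[0,\pi/2]$. Unless $G_{p,q}\equiv0$, the function $re^{i\theta}\mapsto r\tau_{p,q}(\theta)$ is finite and convex on $\C$ \cite[Ch.~5]{B}. In particular $H_{p,q}$ is continuous on $[0,\pi/2]$. Moreover $\tau_{p,q}(\pi-\theta)=\tau_{p,q}(\theta)$. Applying convexity to $e^{i\theta}=\cos\theta+i\sin\theta$ and to $2i\sin\theta=e^{i\theta}+e^{i(\pi-\theta)}$, we get
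\begin{align}
H_{p,q}(\theta)&\le H_{p,q}(0)\cos\theta+H_{p,q}(\pi/2)\sin\theta,\label{upper}\\
H_{p,q}(\theta)&\ge -S[p,q]\cos\theta+H_{p,q}(\pi/2)\sin\theta.\label{lower}
\end{align}

We need the local Borg--Marchenko theorem of Simon \cite{S,GS}, in the form given by Bennewitz \cite{Be}. Let $Q,\tilde Q$ be real and integrable on $[0,t_0]$, and let $M(z),\tilde M(z)$ be the Weyl functions at $0$ of $-\partial_t^2+Q$ and $-\partial_t^2+\tilde Q$, with Dirichlet conditions at $t_0$. If $M-\tilde M=\Oh(e^{-c|z|^{1/2}})$ along a non-real ray, for some $c>0$, then $Q=\tilde Q$ near $0$.

\begin{lem}\label{wall}
For walls $p$ and $q<q_1$,
\[
\limsup_{r\to\infty}\frac1r\log|R_{p,q}-R_{p,q_1}|\le-2d[b,q],
\]
with equality if $b\in\supp(V-W)$. The mirror statement holds for the left wall.
\end{lem}

\begin{proof}
Let $m,\tilde m,n,n_1$ be the logarithmic derivatives at $b$ of $u_p,\tilde u_p,v_q,v_{q_1}$. Then
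\begin{equation}\label{Rformula}
R_{p,q}=\frac{\tilde u_p(b)}{u_p(b)}\,\frac{\tilde m-n}{m-n},\qquad
R_{p,q}-R_{p,q_1}=\frac{\tilde u_p(b)}{u_p(b)}\,\frac{(\tilde m-m)(n-n_1)}{(m-n)(m-n_1)} .
\end{equation}
By Lemma \ref{growth} and \eqref{same}, $|\tilde u_p(b)/u_p(b)|=e^{o(r)}$, while $m,\tilde m\sim k\omega(b)$ and $n,n_1\sim-k\omega(b)$. With \eqref{local} this gives
\[
|R_{p,q}-R_{p,q_1}|=|\tilde m-m|\,e^{-2rd[b,q]+o(r)} .
\]
It remains to show that if $\tilde m-m=\Oh(e^{-cr})$, then $V=W$ near $b$.

Near $b$ put $\rho=|V-E|^{1/4}$, $t=\int_x^b\rho^2$ and $w=\rho u$. Then \eqref{ode} becomes $-w_{tt}+Qw=\pm k^2w$ with $Q=\rho_{tt}/\rho$, and $w_t/w=\rho_t/\rho-\rho^{-2}u'/u$. Do the same for $W$. Since $V-W$ is flat at $b$, the functions $\rho$ and $\tilde\rho$ have the same Cauchy data at $t=0$. By \eqref{local}, imposing a Dirichlet condition at a small $t=t_0$ changes $m$ and $\tilde m$ by exponentially small amounts. So the local Borg--Marchenko theorem gives $Q=\tilde Q$ near $t=0$. Then $\rho=\tilde\rho$, since they solve the same initial value problem. As $x=b-\int_0^t\rho^{-2}$, we conclude that $V=W$ near $b$.
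\end{proof}

The next lemma will supply the contradiction in the proofs of both Lemma \ref{high} and Lemma \ref{all}.

\begin{lem}\label{obstruction}
Let $b\in\supp(V-W)$, and let $p>p'$ and $q<q'$ be walls with $A[b,q]<A[p,a]$. If $H_{p',q'}(\theta)<-2d[b,q]$ for all $\theta<\pi/2$ close to $\pi/2$, then $S[b,q]\le S[p,b]$.
\end{lem}

\begin{proof}
Write
\[
R_{p,q}-1=(R_{p,q}-R_{p,q'})+(R_{p,q'}-R_{p',q'})+(R_{p',q'}-1).
\]
For $\theta$ close to $\pi/2$ we have $d[b,q]<d[p,a]$. By Lemma \ref{wall} the first term then has a strictly larger exponent than the other two, so $H_{p,q}(\theta)=-2d[b,q]$. By continuity $H_{p,q}(\pi/2)=-2A[b,q]$, and \eqref{lower} becomes $2S[b,q]\le S[p,q]$.
\end{proof}

\subsection{High energies}

Let $E>E_0$, $x_\pm=f_\pm(E)$ and $p'<x_-<a<b<x_+<q'$, with $p',q'$ finite. Suppose that $V=W$ on $[p',a]\cup[b,q']$. Then $\{V<E\}=\{W<E\}=(x_-,x_+)$, and \eqref{same} follows from $V_*dx=W_*dx$.

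\begin{lem}\label{small}
For walls $p,q\in(x_-,x_+)$ we have
\begin{equation}\label{type}
H_{p,q}(\pi/2)\le-2\min(A[p,a],A[b,q]).
\end{equation}
Moreover there is $c>0$ such that
\begin{equation}\label{gain}
H_{p',q'}(\theta)\le-c\cos\theta-2\min(A[x_-,a],A[b,x_+])\sin\theta .
\end{equation}
\end{lem}

\begin{proof}
The main point is to find $c>0$, independent of $\theta$, with
\begin{equation}\label{uniform}
H_{p',q'}(\theta)\le-c .
\end{equation}
We do this by computing the expansion of $\log R_{p',q'}$ in two ways.

Put $s=k^2$ and $D(s)=u_{p'}(q')$. This entire function has order at most $1/2$, and $D(0)=q'-p'$. Its zeros are real because $J$ is monotone. They are simple, because at a zero
\[
s\,u_{p'}'(q')\,\partial_sD=-s\int(V-E)u_{p'}^2\,dx=\int(u_{p'}')^2\,dx .
\]
The number $h^{-2}$ is a zero exactly when $E$ is a Dirichlet eigenvalue of $P_V$ on $[p',q']$. The number $-h^{-2}$ is a zero exactly when $-E$ is a Dirichlet eigenvalue of $P_{-V}$ there.

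The Dirichlet eigenvalues of $P_V$ and $P_W$ near $E$ are exponentially close, by \eqref{close} and Lemma \ref{agmon}. So are those of $P_{-V}$ and $P_{-W}$ near $-E$, by Lemma \ref{agmon} alone. As a function of $h^2$, each eigenvalue has derivative $\|u_j'\|_{L^2}^2\ge\pi^2(q'-p')^{-2}$, where $u_j$ is its normalized eigenfunction. It therefore crosses the level $E$, respectively $-E$, exactly once. Hence the zeros $s_j$ of $D$, and the zeros $\tilde s_j$ of the corresponding function for $W$, indexed by $j\in\mathbb Z\setminus\{0\}$, satisfy $|s_j-\tilde s_j|\le C\exp(-c|s_j|^{1/2})$.

There are $\Oh(t^{1/2})$ zeros in $[-t,t]$. So, with a smaller $c$, Hadamard's factorization theorem gives
\begin{equation}\label{shift}
R_{p',q'}=C_0\exp\int_\R\frac{\xi(t)}{t-s}\,dt,\qquad \int_\R|\xi(t)|\,e^{c|t|^{1/2}}dt<\infty .
\end{equation}
Here $C_0=\prod s_j/\tilde s_j>0$, and $\xi$ is the sum of the signed indicator functions of the intervals from $s_j$ to $\tilde s_j$. Thus along each ray
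\begin{equation}\label{even}
\log R_{p',q'}\sim\log C_0-\sum_{\nu\ge0}k^{-2\nu-2}\int t^\nu\xi(t)\,dt .
\end{equation}
Only even powers of $k$ occur.

On the other hand, $m=u_{p'}'/u_{p'}$ solves $m'+m^2=k^2(V-E)$. On $(x_-,x_+)$ this equation has a unique formal solution $k\omega+\sum_{j\ge0}m_jk^{-j}$, and $m_j(x)$ depends only on the jet of $V$ at $x$. This series is the asymptotic expansion of $m$, uniformly on $[a,b]$. Indeed, for a sufficiently long partial sum $m^*$ the error $e=m-m^*$ satisfies $e'+(m+m^*)e=\Oh(r^{-N})$. By Lemma \ref{growth}, $e=\Oh(r)$ and $\re(m+m^*)\ge c'r$ on a neighborhood of $[a,b]$. So $e=\Oh(r^{-N})$ on $[a,b]$.

The parts of the series that are even and odd in $k$ satisfy $m_{\rm even}=-\frac12(\log m_{\rm odd})'$. Since $V-W$ is flat at $a$ and $b$, the integral $\int_a^bm_{\rm even}\,dx$ is the same for $V$ and $W$, and $\tilde m(b)-m(b)=\Oh(r^{-\infty})$. By \eqref{Rformula},
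\[
R_{p',q'}=(1+\Oh(r^{-\infty}))\exp\int_a^b(\tilde m-m)\,dx .
\]
So a branch of $\log R_{p',q'}$ has an expansion in odd powers of $k$ only.

Comparing with \eqref{even}, we find that $C_0=1$ and that all moments of $\xi$ vanish. (These are trace formulas of Gelfand--Levitan--Dikii type.) Consequently, for every $\nu\geq1$,
\[
\left|\int\frac{\xi(t)\,dt}{t-s}\right|=|s|^{-\nu}\left|\int\frac{t^\nu\xi(t)\,dt}{t-s}\right|\le\frac C{\im s}\left(\frac{2\nu}{ecr}\right)^{2\nu}.
\]
The choice $\nu=\lfloor cr/2\rfloor$ proves \eqref{uniform}.

Now let $p,q\in(x_-,x_+)$ be walls and $A_0=\min(A[p,a],A[b,q])$. By Lemma \ref{wall},
\begin{equation}\label{compare}
\limsup r^{-1}\log|R_{p,q}-R_{p',q'}|\le-2A_0\sin\theta .
\end{equation}
For small $\theta$, this and \eqref{uniform} give $H_{p,q}(\theta)\le-2A_0\sin\theta$. Since $S[p,q]=0$, \eqref{type} follows from \eqref{lower}. Using \eqref{compare} again and letting $\theta\to\pi/2$, we get $H_{p',q'}(\pi/2)\le-2A_0$. Finally let $p\to x_-$ and $q\to x_+$. Then \eqref{gain} follows from \eqref{upper} and \eqref{uniform}.
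\end{proof}

\begin{proof}[Proof of Lemma \ref{high}]
If the two actions differ, we may assume by symmetry that $A[b,x_+]<A[x_-,a]$. Choose $p\in(x_-,a)$ with $A[b,x_+]<A[p,a]$. Choose $q\in(x_+,q')$ with $0<2S[b,q]<c$, where $c$ is as in \eqref{gain}. Then $A[b,q]=A[b,x_+]$ and $H_{p',q'}(\theta)<-2d[b,q]$. Lemma \ref{obstruction} gives $S[b,q]\le S[p,b]=0$, a contradiction.
\end{proof}

\subsection{All energies}

When the tails agree, \eqref{type} holds at arbitrarily high energies. This turns the approximate equality of the spectra into an exact identity.

\begin{lem}\label{exact}
Suppose that $V=W$ outside a compact set. Then $[\tilde u_{-\infty},v_\infty]=[u_{-\infty},v_\infty]$ for every real $E$ and every $k$ with $\re k>0$.
\end{lem}

\begin{proof}
Let $\ell$ be any number such that $V=W$ outside $(-\ell,\ell)$, and let $X>\ell$. Consider $u''=(sV-\mu)u$ with $u(-X)=0$, $u'(-X)=1$. Let $G_X(s,\mu)$ be the change in $u(X)$ when $V$ is replaced by $W$. It is entire in $(s,\mu)$, and $G_X(k^2,Ek^2)=G_{-X,X}(k)$.

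Let $E$ be large depending on $X$. Then \eqref{type}, with $[a,b]=[-\ell,\ell]$, gives
\[
\tau_{-X,X}(\pi/2)\le A[-X,X]-2\min(A[-X,-\ell],A[\ell,X])\le2\ell\sqrt E+C_XE^{-1/2}.
\]
For real $k$, the energy $\mathcal E=(u')^2+k^2(E-V)u^2$ satisfies $|\mathcal E'|\le|V'|\mathcal E$ on $[-X,X]$, and likewise for $W$. Hence $|G_{-X,X}(k)|\le C_X$ for real $k$, uniformly in $E$. By the Phragm\'en--Lindel\"of theorem,
\[
|G_X(-\kappa^2,-E\kappa^2)|\le C_X\exp\big(\kappa(2\ell\sqrt E+C_XE^{-1/2})\big),\qquad\kappa>0 .
\]
Fixing $\kappa$ and letting $E\to\infty$, we obtain, for each $s<0$,
\begin{equation}\label{pw}
|G_X(s,-\zeta^2)|\le C_{X,s}\,e^{2\ell\zeta},\qquad\zeta>0 .
\end{equation}
For every complex $s$, the function $z\mapsto G_X(s,z^2)$ is of exponential type. It is bounded on $\R$, locally uniformly in $s$. By the Paley--Wiener--Schwartz theorem, \eqref{pw} holds if and only if its Fourier transform is supported in $[-2\ell,2\ell]$. That Fourier transform is an entire distribution-valued function of $s$. So \eqref{pw} holds for all $s\in\C$.

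Now fix $s>0$. Let $T,\tilde T$ be the transfer matrices of $V,W$ from $-\ell$ to $\ell$, acting on $(u,u')$, and put
\[
\Gamma(m,n)=(-n,\ 1)\,(\tilde T-T)\binom1m .
\]
For $X\le\infty$, let $u_{-X}$ and $v_X$ be the Dirichlet or Weyl solutions of the two-parameter equation. Let $m_X$ and $n_X$ be their logarithmic derivatives at $-\ell$ and $\ell$ respectively. For finite $X$ we have $|G_X|=|u_{-X}(-\ell)\,v_X(\ell)\,\Gamma(m_X,n_X)|$.

Take $\mu=-\zeta^2$ with $\zeta\to+\infty$. By the standard high energy estimates (see \cite[\S2]{GS}), all of $m_X,n_X,m_\infty,n_\infty$ are $\Oh(\zeta)$, and
\begin{gather*}
|u_{-X}(-\ell)v_X(\ell)|=e^{2(X-\ell)\zeta+o(\zeta)},\qquad |T|+|\tilde T|\le e^{2\ell\zeta+o(\zeta)},\\
|m_X-m_\infty|+|n_X-n_\infty|\le e^{-2(X-\ell)\zeta+o(\zeta)} .
\end{gather*}
With \eqref{pw} these give $|\Gamma(m_\infty,n_\infty)|\le e^{(4\ell-2X)\zeta+o(\zeta)}$ for every $X$.

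The function $e^{-2\ell\zeta}\Gamma(m_\infty,n_\infty)$ is holomorphic and polynomially bounded in a half-plane $\re\zeta\ge\zeta_0$, by the Herglotz representation of the Weyl functions. We have shown that it decays faster than any exponential on the real axis. So it vanishes identically. Thus $\Gamma(m_\infty,n_\infty)=0$ as a meromorphic function of $\mu$, for each $s>0$.

Given $E$, take $\ell$ so large that $V\ge E+1$ for $|x|\ge\ell$, and put $s=k^2$ and $\mu=Ek^2$. The identity $\Gamma(m_\infty,n_\infty)=0$ holds for $k>0$, and hence for $\re k>0$ by analyticity. This is the assertion of the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{all}]
For $k=1/h>0$, the two Wronskians in Lemma \ref{exact} vanish exactly when $E$ is an eigenvalue of $P_W$, respectively $P_V$. So the spectra are equal.

For the second claim we may assume, by Sard's theorem and continuity, that $E$ is a regular value of $V$ and $W$ different from $V(a)$ and $V(b)$. Condition \eqref{same} follows from $V_*dx=W_*dx$. Take $p'=-\infty$ and $q'=\infty$. By Lemma \ref{exact}, $H_{p',q'}=-\infty$.

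Suppose that $A[b,\infty)<A(-\infty,a]$. Choose $p<a$ with $V>E$ on $(-\infty,p]$. Then choose $q$ so large that $V(q)>E$ and $S[b,q]>S[p,b]$. This contradicts Lemma \ref{obstruction}. The opposite inequality is excluded in the same way.
\end{proof}

\section{Proof of Theorem \ref{oneh}}\label{sec:oneh}

\begin{proof}
Dividing $V$ and $W$ by $h^2$, we may take $h=1$. Choose $\ell$ such that $V(x)=W(x)=V(-x)$ for $|x|\ge\ell$. Let $T(\mu)=(t_{ij})$ and $\tilde T(\mu)=(\tilde t_{ij})$ be the transfer matrices of $P_V-\mu$ and $P_W-\mu$ from $-\ell$ to $\ell$. Let $n(\mu)$ be the logarithmic derivative at $\ell$ of the solution that decays at $+\infty$. By symmetry, the solution that decays at $-\infty$ has logarithmic derivative $-n$ at $-\ell$. The Wronskian of these two solutions, normalized to equal $1$ at $\ell$ and $-\ell$ respectively, is
\[
\Delta_V=t_{21}-(t_{11}+t_{22})\,n+t_{12}\,n^2 .
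\]

Let $V_t=V+t(W-V)$ for $0\le t\le1$, with eigenvalues $\lambda_j(t)$, normalized eigenfunctions $u_j$ and Green function $g_t$. Let $\mu<\min(\min V,\min W)$. Differentiating the Wronskian, and using Mercer's theorem and Hadamard's variational formula, we get
\[
\partial_t\log\Delta_{V_t}=\int(W-V)\,g_t(x,x)\,dx=\sum_j\frac{\int(W-V)u_j^2\,dx}{\lambda_j(t)-\mu}=\sum_j\partial_t\log(\lambda_j(t)-\mu).
\]
The series is absolutely bounded by $\int|W-V|\,g_t(x,x)\,dx$, so we may integrate it in $t$. This gives
\[
\frac{\Delta_W}{\Delta_V}=\prod_j\frac{\lambda_j^W-\mu}{\lambda_j^V-\mu}=\frac{\Pi_1(\mu)}{\Pi_2(\mu)},
\]
where, by hypothesis, $\Pi_1$ and $\Pi_2$ are coprime monic polynomials with real zeros. Therefore $(b_{ij})=\Pi_2\tilde T-\Pi_1T$ satisfies the meromorphic identity
\[
b_{21}-(b_{11}+b_{22})\,n+b_{12}\,n^2=0 .
\]

It follows that $b_{12}$ vanishes at the poles of $n$. These are the Dirichlet eigenvalues of $P_V$ on $[\ell,\infty)$. For every $L$, comparison with $[\ell,\ell+L]$ shows that at least $L\sqrt\mu/\pi-C_L$ of them lie below $\mu$. Since $|b_{12}|\le C\exp(C|\mu|^{1/2})$, Jensen's formula forces $b_{12}\equiv0$. The same argument now gives $b_{11}+b_{22}\equiv0$, and then $b_{21}\equiv0$.

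At a zero of $\Pi_2$, the real matrix $T$ would be diagonal with trace zero, which contradicts $\det T=1$. So $\Pi_2=1$, and likewise $\Pi_1=1$. Thus $T$ and $\tilde T$ have the same off-diagonal entries, trace and determinant. Hence $(t_{11}-\tilde t_{11})(t_{11}-\tilde t_{22})\equiv0$, and one of the two factors vanishes identically.

Reflecting a potential exchanges the diagonal entries of its transfer matrix. So after possibly reflecting $W$ we have $T=\tilde T$. The Weyl functions $-t_{11}/t_{12}$ on $[-\ell,\ell]$ are then equal, and $V=W$ by the Borg--Marchenko theorem \cite{GS}.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

\begin{proof}
Choose nonzero, nonnegative $\alpha\in C_0^\infty(1,2)$ and $\beta\in C_0^\infty(4,5)$, with $\alpha$ in the Gevrey class of order $\sigma$ for every $\sigma>1$ \cite[\S1.3]{Ho}. Take them so small that $\alpha\le1$ and $0$ is the only critical point of $V^\pm$. An isometry between $V^+$ and $V^-$ would have to fix $0$, so there is none. By Lemma \ref{agmon}, $\delta_{12}(h)$ is exponentially small.

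For the higher eigenvalues, put $V=V^+$ and $W(x)=V^-(-x)$. Then $W$ is obtained from $V$ by reflecting only its restriction to $[-3,3]$. We know that $\delta_E(h)=\Oh(h^\infty)$, and the Bohr--Sommerfeld rules show that consecutive eigenvalues in a compact subinterval of $(0,\infty)$ are at least $ch$ apart \cite{C}. It therefore suffices to prove, for each $\sigma>1$ and $E>10$, that
\begin{equation}\label{quasi}
\dist(\lambda,\spec P_W)=\Oh(\exp(-ch^{-1/\sigma}))\quad\text{for }\lambda\in\spec(P_V)\cap[10,E].
\end{equation}

We solve the Riccati equation on $[-3,3]$ by an optimally truncated iteration, as in \cite{N}. The norms
\[
|f|_\rho=\sum_{j\geq0}\rho^j(j!)^{-\sigma}\max_{[-3,3]}|f^{(j)}|
\]
are submultiplicative. They satisfy $|f'|_{\rho'}\le C(\rho-\rho')^{-\sigma}|f|_\rho$ for $\rho_0/2\le\rho'<\rho\le\rho_0$. Put $m_0=i(\lambda-V)^{1/2}$. Since $V\le9$ on $[-3,3]$, we can fix $\rho_0>0$ so that $|m_0'|_{\rho_0}$ and $|1/m_0|_{\rho_0}$ are bounded uniformly in $\lambda$. Define
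\[
z_0=0,\qquad z_{\nu+1}=-\frac{z_\nu^2+hz_\nu'+hm_0'}{2m_0},
\]
and let $N=\lfloor ch^{-1/\sigma}\rfloor$ and $\rho_\nu=\rho_0(1-\nu/2N)$. We have
\[
z_{\nu+1}-z_\nu=-(2m_0)^{-1}(z_\nu+z_{\nu-1}+h\partial_x)(z_\nu-z_{\nu-1}).
\]
By induction, $|z_{\nu+1}-z_\nu|_{\rho_\nu}\le Ch2^{-\nu}$ for $\nu\le N$. Indeed, each step multiplies the bound by at most $C'(h+hN^\sigma)$, which is less than $1/2$ when $c$ and $h$ are small. With $\epsilon=2^{-N}$, the function $m=m_0+z_N$ thus satisfies
\[
m=m_0+\Oh(h),\qquad hm'+m^2=V-\lambda+\Oh(h\epsilon).
\]
Since $V$ is even near $\pm3$, induction also gives $m(-3)=-\overline{m(3)}$.

The function $w=\exp(h^{-1}\int_{-3}^xm)$ is bounded, and $(P_V-\lambda)w=\Oh(h\epsilon)$. By the energy estimate, the transfer matrices acting on $(u,hu')$ are uniformly bounded on $[-3,3]$. So the matrix $T=(t_{ij})$ from $-3$ to $3$ satisfies
\[
T\binom1{m(-3)}=w(3)\binom1{m(3)}+\Oh(\epsilon).
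\]
As $T$ is real, we can separate real and imaginary parts. We find that $t_{11}$ and $t_{22}$ both equal
\[
\re w(3)+\im w(3)\,\frac{\re m(3)}{\im m(3)}+\Oh(\epsilon).
\]
Reflection exchanges these two entries, so the transfer matrix of $W$ is $T+\Oh(\epsilon)$.

Let $u$ be a normalized eigenfunction of $P_V$ with eigenvalue $\lambda$. Let $\tilde u$ solve $(P_W-\lambda)\tilde u=0$, with $\tilde u=u$ on $(-\infty,-2]$. By the energy estimate, $|u|+|hu'|\le C\|u\|_{L^2(-3,-2)}$ on $[-3,3]$ for small $h$. Hence $\tilde u-u$ and $h(\tilde u-u)'$ are $\Oh(\epsilon)$ on $[2,3]$, and the $L^2$ norm of $u$ outside $(-2,3)$ is bounded below. Passing from $\tilde u$ to $u$ with a cutoff on $[2,3]$ gives a quasimode for $P_W$, with norm bounded below and error $\Oh(\epsilon)$. This proves \eqref{quasi}.
\end{proof}

\end{document}
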